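\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{times}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\MI}{\mathrm I}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand\norm[1]{\lVert#1\rVert}

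\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}

\begin{document}
\title{Entropy and Optimal Reconstruction of\\ Anisotropic Random Geometric Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A random geometric graph records, for each pair among $n$ independent Gaussian points, whether their inner product exceeds a threshold. We determine how much a dense graph of this kind reveals about its points in the critical regime, where the dimension is comparable to $n$. For a general covariance spectrum, we prove an explicit variational formula in two scalar variables for the limiting entropy of the graph, and hence for its relative entropy with respect to the Erd\H os--R\'enyi graph. The optimizer gives the exact limit of the least mean square error with which the inner products can be reconstructed. The results also cover the isotropic and spherical models, and solve a Bayesian matrix estimation problem of extensive rank with nonlinear entrywise observations. The main step shows that, given the observations, the inner products of a new point with the old ones are approximately Gaussian, with a covariance in generic position relative to the coordinate axes. This leads to a Hamilton--Jacobi equation for the entropy, in which shocks are excluded by a monotonicity property of free convolution.
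\end{abstract}
\centerline{\emph{Keywords:} geometric graphs, entropy, extensive-rank matrix estimation, free probability}

\section{Introduction}
We study the anisotropic random geometric graph of Eldan and Mikulincer \cite{EM}, and ask how much it reveals about the points from which it was built. Think of a network whose nodes have many hidden attributes of unequal importance, and in which similar nodes are linked. An observer may first test whether such attributes exist. Once they are known to exist, the question becomes how accurately the hidden similarities can be read from the links.

Fix $p\in(0,1)$, let $\alpha\in[0,\infty)^d$ and let $D_\alpha$ be the diagonal matrix with diagonal $\alpha$. Sample $X_1,\dots,X_n$ independently from $\cN(0,D_\alpha)$ and put $S_{ij}=\langle X_i,X_j\rangle$. The graph $G=G(n,p,\alpha)$ contains the edge $ij$ when $S_{ij}\ge t_{p,\alpha}$, where the threshold is chosen so that this has probability $p$. Both $d$ and $\alpha$ may depend on $n$. Rescaling $\alpha$ does not affect the graph, so we assume that $\norm{\alpha}_2=1$, which gives $\Var(S_{12})=1$.

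Two quantities measure what the graph knows. The first is its Shannon entropy $\Ent[G]$. This is the mutual information between the graph and the points. It also determines the relative entropy with respect to the Erd\H os--R\'enyi graph: with $h(p)=-p\ln p-(1-p)\ln(1-p)$,
\begin{equation}\label{eq:KL}
\Ent[G(n,p,\alpha)\,\|\,G(n,p)]=\binom n2h(p)-\Ent[G(n,p,\alpha)].
\end{equation}
The second is $\EE\Var(S_{12}\mid G)$, the least mean square error of an estimator of an inner product. There are $nd$ unknown coordinates and $\binom n2$ observed bits, so the passage from a recoverable geometry to an unrecoverable one takes place at $d\asymp n$. We compute the limits of both quantities throughout this passage.

\subsection{Previous work}
The testing problem was introduced by Bubeck, Ding, Eldan and R\'acz \cite{BDER} for the graph $G(n,p,d)$ built from uniform points on the sphere, where the threshold is $d\asymp n^3$. In the anisotropic model, part (a) of the next theorem was proved in \cite{EM}. Part (b) was conjectured there and proved by Brennan, Bresler and Huang \cite{BBH}.
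\begin{theorem}
Fix $p\in(0,1)$. The total variation distance between $G(n,p,\alpha)$ and $G(n,p)$\\
(a) tends to $1$ if $(\norm{\alpha}_2/\norm{\alpha}_3)^6\ll n^3$,\\
(b) tends to $0$ if $(\norm{\alpha}_2/\norm{\alpha}_3)^6\gg n^3$.
\end{theorem}
On the sphere, the critical window has been described by Mao and Wee \cite{MWee}, and sparse graphs are treated in \cite{LMSY,HMS,Du1,Du2}.

Reconstruction needs far more vertices than detection. Estimators of the inner products are analyzed in \cite{AD,FZ} for isotropic points, and by Mao and Muthukumar \cite{MM} for the present model. In the opposite direction, Mao and Zhang \cite{MZ} used rate--distortion theory to show that, in the isotropic case, the error cannot vanish when $d\gtrsim nh(p)$. These results locate the scale of the transition. To our knowledge, neither the limiting error nor the limiting entropy was known for any finite positive value of $d/n$, even on the sphere.

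The difficulty is that $S$ has rank proportional to its size. For matrices of bounded rank there is a general theory of exact formulas, see \cite{LM}, which uses the fact that two posterior samples have a finite-dimensional overlap. For extensive rank, a mean-field solution was proposed in \cite{KKMSZ}, but was later found to omit terms of leading order \cite{MKMZ}. Exact answers are available for additive Gaussian noise \cite{BABP,MKMZ,PBM}, where the whole problem is orthogonally invariant, and for random sensing matrices \cite{XMZK}, where the measurements supply the randomness for a central limit theorem. Thresholding the entries breaks the invariance and supplies no such randomness.

\subsection{Main results and ideas}
In the critical regime the role of the dimension is played by a probability measure on $[0,\infty)$. Our only hypothesis is that
\begin{equation}\label{eq:hyp}
\rho_n:=\sum_{k=1}^d\alpha_k^2\,\delta_{\sqrt n\,\alpha_k}\quad\text{converges weakly to a probability measure }\rho .
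\end{equation}
For isotropic points with $d/n\to c\in(0,\infty]$, the measure $\rho$ is the point mass at $c^{-1/2}$. The spectrum $\alpha_k\propto k^{-1/3}$ discussed in \cite{EM}, with $d/n\to c\in(0,\infty)$, gives a measure of unbounded support.

For $\tau\ge0$, let $\mu_\tau$ be the probability measure whose Cauchy transform $g=\int(z-x)^{-1}d\mu_\tau(x)$ satisfies
$$z=\frac1g+\tau g+\int\frac{g}{1-xg}\,d\rho(x).$$
It is a centered generalized Marchenko--Pastur law of variance $1+\tau$. The covariance enters our formula through the function
\begin{equation}\label{eq:defI}
\cI_\rho(\gamma)=\iint\ln|x-y|\,d\mu_{1/\gamma}(x)\,d\mu_{1/\gamma}(y)+\frac12\ln\gamma+\frac14,\qquad \cI_\rho(0)=0.
\end{equation}
Let $\xi$ be a standard Gaussian, $\Phi$ its distribution function and $t_p=\Phi^{-1}(1-p)$. The edge density enters through
\begin{equation}\label{eq:defJ}
J(\lambda)=\EE\,h\Big(\Phi\big(\sqrt{\lambda-1}\,\xi-\sqrt\lambda\,t_p\big)\Big),\qquad \cE(\lambda)=\frac1\lambda+2J'(\lambda),\qquad\lambda\ge1 .
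\end{equation}
If a standard Gaussian is known up to a Gaussian error of variance $1/\lambda$, then $J(\lambda)$ is the remaining entropy of the event that it exceeds $t_p$. The number $\cE(\lambda)$ is the variance that remains once we also learn whether this event occurred.

\begin{theorem}\label{thm:main}
Fix $p\in(0,1)$ and assume \eqref{eq:hyp}.\\
(a) The entropy satisfies
$$\frac{\Ent[G(n,p,\alpha)]}{\binom n2}\longrightarrow\inf_{\lambda\ge1}\ \sup_{\gamma\ge0}\ \Big\{\cI_\rho(\gamma)+J(\lambda)-\frac12\ln\Big(1+\frac\gamma\lambda\Big)\Big\}.$$
The infimum is attained at a single point $\lambda_*$, given by the unique solution $(\gamma_*,\lambda_*)$ of
\begin{equation}\label{eq:fixed}
2\cI_\rho'(\gamma)=\cE(\lambda)=\frac1{\gamma+\lambda},\qquad\gamma>0,\ \lambda\ge1 .
\end{equation}
(b) The least mean square error satisfies
$$\EE\Var\big(S_{12}\mid G(n,p,\alpha)\big)\longrightarrow\cE(\lambda_*).$$
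Both statements also hold for the spherical graph $G(n,p,d)$ with $d/n\to c\in(0,\infty]$, with $\rho=\delta_{c^{-1/2}}$ and the inner products scaled to have variance one.
\end{theorem}

An observer who sees only whether $12$ is an edge makes the limiting error $\cE(1)$. The theorem decides exactly when the rest of the graph helps.

\begin{corollary}\label{cor}
The limits in Theorem \ref{thm:main} depend continuously on $\rho$, and the limiting error is positive. If $\rho\ne\delta_0$, then $\cE(\lambda_*)<\cE(1)$ and the relative entropy \eqref{eq:KL} is of order $n^2$. If $\rho=\delta_0$, then $\cE(\lambda_*)=\cE(1)$ and \eqref{eq:KL} is $o(n^2)$.
\end{corollary}

Our proof gives neither a rate of convergence nor an efficient estimator. The uniqueness in \eqref{eq:fixed} suggests the following.
\begin{conjecture}
Given $\alpha$, the error $\cE(\lambda_*)+o(1)$ can be attained in time polynomial in $n$ and $d$.
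\end{conjecture}

The formula has the form which the expectation consistent approximation \cite{OW} and the replica method \cite{Kab} predict for a signal that is uniformly rotated before its coordinates are observed. Thus the theorem says, informally, that the vector $(S_{ij})_{i<j}$ behaves as though it had been rotated in $\RR^{\binom n2}$, although its law has only the symmetries of $\RR^n$. The proof has three parts.

First we add a vertex. Given the old points, its inner products with them form a Gaussian vector with a random covariance $M$; this is the basis of the entropy bounds of \cite{BG,EM}. Given only the observations, the vector is a mixture of Gaussians in which $M$ still has fluctuations of leading order. We show that the mixture is nevertheless close to a single Gaussian $\cN(0,\Sigma)$. The argument combines the rotation behind Kac's characterization of the normal law \cite{Kac} with the pinning device of \cite{Mon,RT}.

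Next we need to understand $\Sigma$, a posterior mean for which we have no formula. We show that it is almost independent of any $O(n)$ bits of information about itself. A few diagonal sign matrices carry only that many bits. Together with exchangeability, this puts $\Sigma$ in generic position with respect to all diagonal matrices at once. A central limit theorem follows for the posterior law of an unobserved inner product.

Finally we reveal each pair with probability $t$, and add Gaussian observations of strength $\gamma$. The central limit theorem expresses the $t$-derivative of the entropy through its $\gamma$-derivative. Relations of this kind were used by Reeves and Pfister \cite{RP} for linear regression, and the Hamilton--Jacobi approach to inference is developed in \cite{Mou,CMX}. At $t=0$ the problem is orthogonally invariant and the answer is $\cI_\rho$. We prove that $\cI_\rho$ is convex in $\ln\gamma$ for every $\rho$, deduce that the equation has a classical solution, and identify the entropy with it.

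\section{Preliminaries}
We write $N=\binom n2$. The Euclidean, Hilbert--Schmidt and operator norms are $|\cdot|$, $\norm{\cdot}_{HS}$ and $\norm{\cdot}_{op}$. We use $\Ent$ for Shannon or differential entropy, $\MI$ for mutual information, $\cL$ for a law and $\cW_2$ for the quadratic Wasserstein distance. The letter $\xi$ denotes standard Gaussian noise independent of everything introduced before it. Constants $C$ do not depend on $n$.

We often use the following fact about concave functions on an open interval:
\begin{equation}\label{eq:concave}
\text{if $f_n\to f$ pointwise, $x_n\to x$ and $f'(x)$ exists, then $f_n'(x_n)\to f'(x)$.}
\end{equation}
For positive semi-definite $n\times n$ matrices, the Powers--St\o rmer inequality gives
\begin{equation}\label{eq:PS}
\cW_2^2(\cN(0,A),\cN(0,B))\le\norm{A^{1/2}-B^{1/2}}_{HS}^2\le\sqrt n\,\norm{A-B}_{HS}.
\end{equation}

\paragraph{Gaussian observations.} Let $w\in\RR^m$ have finite fourth moments, let $x=\sqrt\gamma\,w+\xi$, and let $\cA$ be some side information. Then \cite{GSV,PP}
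\begin{equation}\label{eq:IMMSE}
\frac{d}{d\gamma}\MI(w;x\mid\cA)=\frac12\EE\Tr\,\Cov(w\mid x,\cA),\qquad
\frac{d^2}{d\gamma^2}\MI(w;x\mid\cA)=-\frac12\EE\Tr\big(\Cov(w\mid x,\cA)^2\big).
\end{equation}
In particular $\MI(w;x\mid\cA)\le\gamma\EE|w|^2/2$. The density $q$ of $x$ satisfies $-\nabla^2\ln q\preceq\Id$ and $\EE|\nabla\ln q(x)|^2\le m$. So, as in \cite{PW}, any random vector $x'$ which has a density and is coupled with $x$ satisfies
\begin{equation}\label{eq:PW}
\Ent[x']\le-\EE\ln q(x')\le\Ent[x]+\sqrt{m\,\EE|x-x'|^2}+\tfrac12\EE|x-x'|^2 .
\end{equation}

Suppose that $w$ comes with random labels $y\in\{0,1\}^m$. To \emph{observe} $(w,y)$ with parameters $(t,\gamma)$ is to see $x$, a random set $T$ which contains each index independently with probability $t$, and the labels $y_T$. Define
\begin{align}\label{eq:Lambda}
\Lambda_{t,\gamma}(w,y\mid\cA)&=\MI(w;x\mid\cA)+\Ent[y_T\mid x,T,\cA]\\
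&=\Ent[y_T\mid T,\cA]+\MI(w;x\mid y_T,T,\cA).\nonumber
\end{align}
Differentiating the first expression in $t$ and the second in $\gamma$ gives
\begin{equation}\label{eq:derivs}
\partial_t\Lambda=\sum_j\Ent\big[y_j\mid x,T\setminus\{j\},y_{T\setminus\{j\}},\cA\big],\qquad
\partial_\gamma\Lambda=\frac12\sum_j\EE\Var(w_j\mid x,T,y_T,\cA).
\end{equation}
Both derivatives decrease when more is observed, so $\Lambda$ is concave in each variable separately.

\begin{lemma}\label{lem:cont}
If $\EE|w-w'|^2\le\delta m$ and $\EE\#\{j:y_j\ne y_j'\}\le\delta m$ with $\delta\le\frac12$, then
$$|\Lambda_{t,\gamma}(w,y\mid\cA)-\Lambda_{t,\gamma}(w',y'\mid\cA)|\le m\big(h(\delta)+\sqrt{\gamma\delta}+\gamma\delta\big).$$
\end{lemma}
\begin{proof}
Replace $y$ by $y'$ in the first line of \eqref{eq:Lambda}. The change is at most the entropy of the set on which they differ, which is at most $mh(\delta)$. Then replace $w$ by $w'$ in the second line, applying \eqref{eq:PW} conditionally and in both directions.
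\end{proof}

\paragraph{Decoupling.} Talagrand's inequality \cite{Tal} states that $\cW_2^2(\nu,\cN(0,A))\le2\norm{A}_{op}\Ent[\nu\,\|\,\cN(0,A)]$. Applying it to conditional laws gives the following.
\begin{lemma}\label{lem:decouple}
Let $\zeta$ be a standard Gaussian vector and $\omega$ a discrete random variable. There is a standard Gaussian vector $\zeta'$, independent of $\omega$, with $\EE|\zeta-\zeta'|^2\le2\Ent[\omega]$.
\end{lemma}
Such couplings prove concentration. Indeed, if $\omega=\one\{f>\EE f\}$ and $f'$ is a copy of $f$ independent of $\omega$, then
\begin{equation}\label{eq:conc}
\EE|f-\EE f|=2\EE[\omega(f-f')]\le2\EE|f-f'| .
\end{equation}

\paragraph{Log-concave measures.} Let $\pi\propto e^{-\mathcal V}$ with $\Id\preceq\nabla^2\mathcal V\preceq C\,\Id$, and let $P_s$ be the semigroup of the diffusion $dz_s=-\nabla\mathcal V(z_s)ds+\sqrt2\,dB_s$. Then (see \cite{BGL})
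\begin{equation}\label{eq:semigroup}
\Var_\pi f\le\EE_\pi|\nabla f|^2,\qquad\Cov_\pi(g,f)=\int_0^\infty\EE_\pi\langle\nabla P_sg,\nabla f\rangle\,ds .
\end{equation}
Two solutions driven by the same Brownian motion satisfy $|z_s-z_s'|\le e^{-s}|z_0-z_0'|$. For a second such measure $\tilde\pi\propto e^{-\tilde{\mathcal V}}$, the same coupling gives
\begin{equation}\label{eq:W2stab}
\cW_2(\pi,\tilde\pi)\le\sup|\nabla\mathcal V-\nabla\tilde{\mathcal V}| .
\end{equation}

\paragraph{Smoothed labels.} For $\sigma\ge0$, the \emph{smoothed labels} of $w$ are $y_j=\one\{w_j+\sigma\ell_j\ge t_p\}$, where the $\ell_j$ are independent standard logistic variables. With these labels we write $\Lambda_{t,\gamma}(w\mid\cA)$, and $\Lambda_{t,\gamma}(\Sigma)$ if $w\sim\cN(0,\Sigma)$ and there is no side information. For $\sigma>0$, the negative log-likelihood of a label is one of the functions $V(u)=\ln(1+e^{\pm(u-t_p)/\sigma})$. They are convex and their first three derivatives are bounded. Also, if $\sigma>0$ is fixed and $\EE|w-w'|^2=o(m)$, then the labels of $w$ and $w'$, generated with the same $\ell_j$, differ at $o(m)$ places in expectation.

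For $1\le\lambda\le\infty$ let $a_\lambda\sim\cN(0,1-1/\lambda)$ and $S=a_\lambda+\lambda^{-1/2}\xi$, and let $Y$ be the smoothed label of $S$. Put
$$J(\lambda)=\Ent[Y\mid a_\lambda],\qquad\cE(\lambda)=\EE\Var(S\mid a_\lambda,Y),\qquad\cE_t(\lambda)=\frac{1-t}\lambda+t\,\cE(\lambda).$$
These functions are smooth on $[1,\infty)$ and continuous in $\sigma\ge0$. By the next lemma, they agree with \eqref{eq:defJ} when $\sigma=0$.

\begin{lemma}\label{lem:scalar}
We have $\cE_t=1/\lambda+2tJ'$ and $\cE_t'\le-\cE_t^2<0$ on $[1,\infty)$. The function $\lambda\cE_t(\lambda)$ is nondecreasing, strictly increasing if $t>0$, and tends to $1$. If $\sigma>0$, the relation
$$\cH(t,\cE_t(\lambda))=J(\lambda),\qquad 0\le t\le1,\quad1\le\lambda\le\infty,$$
defines a continuous function $\cH(t,e)$, smooth where $e>0$, and $0\le\partial_e\cH\le B$ for some $B=B(\sigma)$.
\end{lemma}
\begin{proof}
Knowing $a_\lambda$ is equivalent to a Gaussian observation of $S$ with $\gamma=\lambda-1$. For this scalar problem $\Lambda_{t,\gamma}=\frac12\ln\lambda+tJ$ and $2\partial_\gamma\Lambda=\cE_t$, which gives the first identity. Let $v$ be the posterior variance, so that $\cE_t=\EE v$ and, by \eqref{eq:IMMSE}, $\cE_t'=-\EE v^2\le-\cE_t^2$. The likelihood of a label is log-concave, so $v\le1/\lambda$, with strict inequality when the label is revealed. Hence $(\lambda\cE_t)'=\EE[v(1-\lambda v)]$ has the stated sign. Since $J$ is bounded, the monotone function $\lambda\cE_t-1=2t\lambda J'$ tends to $0$.

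If $\sigma>0$ and $\kappa=\sup V''$, the Cram\'er--Rao inequality gives $v\ge1/(\lambda+\kappa)$. Thus
\[
0\le\partial_e\cH=\frac{1/\lambda-\cE}{2\EE v^2}\le\frac{\kappa(\lambda+\kappa)}{2\lambda}\le\frac{\kappa(1+\kappa)}2.\qedhere
\]
\end{proof}

\section{Estimates for a new vertex}\label{sec:vertex}
In this section and the next one we assume that
\begin{equation}\label{eq:bounded}
\sqrt n\,\norm{\alpha}_\infty\le L\quad\text{and}\quad\sigma>0,\qquad\text{with $L$ and $\sigma$ fixed.}
\end{equation}
Write $S=ZD_\alpha Z^T$, where $Z$ is an $n\times d$ standard Gaussian matrix, and set $M=ZD_\alpha^2Z^T$. The inner products of a new point with the old ones form a vector $w$ whose law given $Z$ is $\cN(0,M)$.

We have $n\EE M_{12}^2\le L^2$ and $n\EE(M_{11}-1)^2\le2L^2$. The variables $S_{12}$, $\sqrt nM_{12}$ and $M_{11}$ have bounded fourth moments. Moreover $\EE\norm{ZD_\alpha}_{op}\le1+L$ by Chevet's inequality, so by Gaussian concentration $\norm M_{op}\le C_0:=(L+2)^2$ with probability $1-o(1)$. Hence $\bar M=M\one\{\norm M_{op}\le C_0\}$ satisfies $\EE\norm{M-\bar M}_{HS}^2=o(n)$.

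Let $Y_{ij}$ be the smoothed label of $S_{ij}$. Let $\cO$ consist of an observation of $(S_{ij},Y_{ij})_{i<j}$ with parameters $(t,\gamma)$, together with the auxiliary observations
$$\cG_\eps=\big(\sqrt{\eps n}\,M_{ij}+\xi_{ij}\big)_{i<j}.$$
Define
$$F_n(t,\gamma,\eps)=\frac1N\Big(\MI(Z;\cG_\eps)+\Lambda_{t,\gamma}\big((S_{ij})_{i<j}\mid\cG_\eps\big)\Big).$$
The derivatives in $t$ and $\gamma$ are given by \eqref{eq:derivs}, and in the same way $\partial_\eps F_n=\frac n2\EE\Var(M_{12}\mid\cO)$. So the $F_n$ are uniformly Lipschitz and separately concave. We pass to a subsequence along which they converge locally uniformly to a function $F$.

Fix $t\in(0,1)$ and $\gamma>0$. Call $\eps>0$ \emph{regular} if $\partial_\eps F(t,\gamma,\eps)$ exists; all but countably many values are regular. Put
$$\Sigma=\EE[\bar M\mid\cO],\qquad\text{so that}\quad0\preceq\Sigma\preceq C_0\,\Id\quad\text{and}\quad\EE\sum_j(\Sigma_{jj}-1)^2=o(n).$$
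To express genericity, define for a symmetric matrix $\Gamma$ and $r\ge0$
$$\osc_r(\Gamma)=\frac1n\max\Tr(D_0\Gamma D_1\Gamma\cdots D_r\Gamma).$$
The maximum is over diagonal matrices with entries in $\{0,\pm1\}$ such that $\Tr D_0=0$ and $D_0D_i=0$ for $1\le i\le r$. This section proves the following.

\begin{theorem}\label{thm:vertex}
Let $\eps$ be regular. For all fixed $r\ge0$, $t'\in[0,1]$ and $\gamma'\ge0$,\\
(a) $\EE\,\cW_2^2\big(\cL(w\mid\cO),\cN(0,\Sigma)\big)=o(n)$,\\
(b) $\EE\,\osc_r\big(\Sigma(\Id+\gamma'\Sigma)^{-1}\big)=o(1)$,\\
(c) $\EE\big|\Lambda_{t',\gamma'}(\Sigma)-\EE\Lambda_{t',\gamma'}(\Sigma)\big|=o(n)$.
\end{theorem}

For random matrices we write $A\approx A'$ if $\EE\norm{A-A'}_{HS}^2=o(n)$. Thus $\Sigma\approx\EE[M\mid\cO]$.

\subsection{Stability of the posterior mean}
Put $e_M=2\partial_\eps F(t,\gamma,\eps)$. The diagonal of $M$ is nearly deterministic, so \eqref{eq:concave} shows that
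\begin{equation}\label{eq:mmseM}
\EE\norm{M-\EE[M\mid\cO_n]}_{HS}^2=ne_M+o(n)
\end{equation}
whenever $\cO_n$ is an observation with parameters $(t,\gamma_n,\eps_n)\to(t,\gamma,\eps)$.

\begin{lemma}\label{lem:side}
If $\omega$ is any random variable with $\MI(M;\omega\mid\cO)=o(n^2)$, then $\EE[M\mid\cO,\omega]\approx\Sigma$.
\end{lemma}
\begin{proof}
Choose $\eta\to0$ so slowly that $\MI(M;\omega\mid\cO)=o(\eta n^2)$. Let $\cG$ be a fresh auxiliary observation of strength $\eta$. By the chain rule,
$$\MI(M;\cG\mid\cO)\le\MI(M;\omega\mid\cO)+\MI(M;\cG\mid\cO,\omega).$$
By \eqref{eq:IMMSE}, the left side is at least $\frac{\eta n}2\sum_{i<j}\EE\Var(M_{ij}\mid\cO,\cG)$, and the last term is at most $\frac{\eta n}2\sum_{i<j}\EE\Var(M_{ij}\mid\cO,\omega)$. The pair $(\cO,\cG)$ is equivalent to an observation with parameter $\eps+\eta$. By \eqref{eq:mmseM}, the mean square error of $\EE[M\mid\cO,\omega]$ is therefore at least $ne_M-o(n)$. That of $\EE[M\mid\cO]$ is $ne_M+o(n)$, and Pythagoras' theorem finishes the proof.
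\end{proof}

\begin{lemma}\label{lem:copy}
Let $\omega$ be a function of $\cO$ which takes at most $e^{Cn}$ values. There is a copy $\Sigma'$ of $\Sigma$, independent of $\omega$, with $\Sigma'\approx\Sigma$.
\end{lemma}
\begin{proof}
Generate the model from a standard Gaussian vector $\zeta$. It consists of $Z$, the Gaussian noises, and two more coordinates for each pair, which determine $\ell_{ij}$ and membership in $T$ through monotone maps. Lemma \ref{lem:decouple} gives $\zeta'$, independent of $\omega$, with $\EE|\zeta-\zeta'|^2=O(n)$. We mark the objects generated by $\zeta'$ with primes.

When $\norm M_{op},\norm{M'}_{op}\le C_0$, both $\norm{S-S'}_{HS}$ and $\sqrt n\norm{M-M'}_{HS}$ are at most $C\norm{Z-Z'}_{HS}$. On the complementary event we use the fourth moment bounds. It follows that $M\approx M'$, and that the continuous parts $x,x'$ of $\cO,\cO'$ satisfy $\EE|x-x'|^2=o(n^2)$. Since $S_{ij}+\sigma\ell_{ij}$ has a bounded density, the discrete parts differ at $o(n^2)$ pairs in expectation.

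We compare both posterior means with a third estimator. Choose $\eta\to0$ with $\EE|x-x'|^2=o(\eta n^2)$, and let $\cC$ be obtained from $\cO$ by replacing $x$ with $x+\sqrt\eta\,\xi$. This is an observation with parameters $(t,\frac\gamma{1+\eta},\frac\eps{1+\eta})$. By \eqref{eq:mmseM}, $\hat M=\EE[M\mid\cC]$ estimates $M$ with mean square error $ne_M+o(n)$. As $\EE[M\mid\cO,\cC]=\EE[M\mid\cO]$, Pythagoras' theorem gives $\hat M\approx\Sigma$.

Given $\cO'$, the discrete part of $\cC$ has entropy $o(n^2)$. Its continuous part is equivalent to $x-x'+\sqrt\eta\,\xi$, which carries information at most $\EE|x-x'|^2/(2\eta)$. So $\MI(M';\cC\mid\cO')=o(n^2)$. By Lemma \ref{lem:side}, the best estimator of $M'$ from $(\cO',\cC)$ is $\approx\Sigma'$ and has error $ne_M+o(n)$. Since $M\approx M'$, the estimator $\hat M$ also attains this error. Hence $\hat M\approx\Sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vertex}(b) and (c)]
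Let $\Gamma=\Sigma(\Id+\gamma'\Sigma)^{-1}$, and let $\omega=(D_0,\dots,D_r)$ be a maximizer in the definition of $\osc_r(\Gamma)$. Take $\Sigma'$ from Lemma \ref{lem:copy}. The map $\Sigma\mapsto\Gamma$ is $1$-Lipschitz in the Hilbert--Schmidt norm, so $\Gamma'\approx\Gamma$. All the matrices have bounded operator norm, and therefore
$$n\,\EE\osc_r(\Gamma)=\EE\Tr\big(D_0\,\EE[\Gamma'D_1\Gamma'\cdots D_r\Gamma'\mid\omega]\big)+o(n).$$
Given $\omega$, the law of $\Gamma'$ is invariant under permutations of the vertices. A transposition of two indices in the support of $D_0$ fixes $D_1,\dots,D_r$, because these vanish at both indices. So the diagonal of the conditional expectation is constant on the support of $D_0$. Since $\Tr D_0=0$, the trace vanishes, which proves (b).

For (c), apply Lemma \ref{lem:copy} to the indicator that $\Lambda_{t',\gamma'}(\Sigma)$ exceeds its mean. By \eqref{eq:PS} and Lemma \ref{lem:cont}, $\EE|\Lambda_{t',\gamma'}(\Sigma)-\Lambda_{t',\gamma'}(\Sigma')|=o(n)$. Now use \eqref{eq:conc}.
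\end{proof}

\subsection{The mixture is nearly Gaussian}
The idea is to view a normalized sum of $k$ new rows in two ways. The rows share the covariance $M$, so the sum has the law of a single row. But they are nearly independent, so they can also be regarded as having $k$ nearly independent covariances, whose average is close to $\Sigma$.

\begin{proof}[Proof of Theorem \ref{thm:vertex}(a)]
Fix $\delta\in(0,1)$ and integers $k,K\ge2$. Put $\tilde M=\bar M+\delta\,\Id$ and $\tilde\Sigma=\Sigma+\delta\,\Id$. Given $(M,\cO)$, let $w_1,w_2,\dots$ be independent with law $\cN(0,\tilde M)$. Passing from $\cL(w\mid\cO)$ to $\cL(w_1\mid\cO)$, or from $\cN(0,\Sigma)$ to $\cN(0,\tilde\Sigma)$, costs at most $\delta n+o(n)$ in $\EE\cW_2^2$. As $\delta$ is arbitrary, it suffices to show that
\begin{equation}\label{eq:goal}
\EE\,\cW_2^2\big(\cL(w_1\mid\cO),\cN(0,\tilde\Sigma)\big)=o(n).
\end{equation}

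\emph{Step 1: making the rows nearly independent.} The numbers $h_j=\Ent[w_{j+1}\mid\cO,w_1,\dots,w_j]$ are nonincreasing. They lie between $\frac n2\ln(2\pi e\delta)$ and $\frac n2\ln(2\pi e(C_0+1))$, in an interval of length $C_\delta n$. So there is $j\le kK$ with $h_j-h_{j+k}\le C_\delta n/K$. Put $\cA=(\cO,w_1,\dots,w_j)$ and $u_i=w_{j+i}$ for $1\le i\le k$. Then
\begin{equation}\label{eq:total}
\EE\,\Ent\Big[\cL(u_1,\dots,u_k\mid\cA)\,\Big\|\,\bigotimes_i\cL(u_i\mid\cA)\Big]=\sum_{i=0}^{k-1}(h_j-h_{j+i})\le\frac{kC_\delta n}K .
\end{equation}

\emph{Step 2: giving each row its own covariance.} Given $(\cA,u_1,\dots,u_k)$, sample independently $M_i\sim\cL(M\mid\cA,u_i)$. Each triple $(\cA,u_i,M_i)$ has the law of $(\cA,u_i,M)$. The same kernel is applied to both measures in \eqref{eq:total}, so the bound there remains true with the pairs $(u_i,M_i)$ in place of the $u_i$. Under the product measure, the law of $(u_i)_i$ given $\cA$ and $(M_i)_i$ is $\bigotimes_i\cN(0,\tilde M_i)$. Set $u=k^{-1/2}\sum_iu_i$, a $1$-Lipschitz function of $(u_i)_i$. The chain rule and Talagrand's inequality give
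\begin{equation}\label{eq:sum}
\EE\,\cW_2^2\Big(\cL(u\mid\cA,M_1,\dots,M_k),\ \cN\Big(0,\frac1k\sum_i\tilde M_i\Big)\Big)\le2(C_0+1)\frac{kC_\delta n}K .
\end{equation}

\emph{Step 3: averaging the covariances.} For $i\ne l$,
$$\MI(M_i;M_l\mid\cO)\le\MI(M_i;\cA\mid\cO)+\MI(M_i;M_l\mid\cA)\le jC_\delta n+\frac{kC_\delta n}K=O(n).$$
Lemma \ref{lem:side} gives $\EE[\tilde M_i\mid\cO,M_l]\approx\tilde\Sigma$, so $\EE\Tr\big((\tilde M_i-\tilde\Sigma)(\tilde M_l-\tilde\Sigma)\big)=o(n)$. Therefore
\begin{equation}\label{eq:average}
\EE\Big\lVert\frac1k\sum_i\tilde M_i-\tilde\Sigma\Big\rVert_{HS}^2\le\frac{C_0^2n}k+o(n).
\end{equation}

Given $(M,\cO)$, the vector $u$ has law $\cN(0,\tilde M)$, so $\cL(u\mid\cO)=\cL(w_1\mid\cO)$. By \eqref{eq:sum}, \eqref{eq:average}, \eqref{eq:PS} and the convexity of $\cW_2^2$, the left side of \eqref{eq:goal} is at most $Cn(kC_\delta/K+k^{-1/2})+o(n)$. Let $n\to\infty$, then $K\to\infty$, and then $k\to\infty$.
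\end{proof}

\section{An equation for the entropy}
We keep the setting of Section \ref{sec:vertex}, and abbreviate $F(t,\gamma)=F(t,\gamma,0)$. By the model on $n+1$ vertices we mean the one with an additional point, the same $\alpha$, and the same observation of each pair.

\begin{theorem}\label{thm:HJ}
Suppose that $F$ is differentiable at $(t,\gamma)\in(0,1)\times(0,\infty)$. Then $\nabla F(t,\gamma)=(J(\lambda),\frac12\cE_t(\lambda))$ for some $\lambda\in[1,\infty]$. That is,
\begin{equation}\label{eq:HJ}
\partial_tF=\cH(t,2\partial_\gamma F).
\end{equation}
Moreover, along a further subsequence there are $\eps_n\to0$ with the following property. In the model on $n+1$ vertices with parameters $(t,\gamma,\eps_n)$, there is a function $\hat a$ of the observations other than $Y_{12}$ such that $(\hat a,S_{12})$ converges in law to $(a_\lambda,S)$.
\end{theorem}

\subsection{Gaussian vectors with generic covariance}
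\begin{lemma}\label{lem:generic}
Fix $t\in(0,1)$ and $\gamma>0$. Let $\Sigma$ be a deterministic sequence of matrices with $0\preceq\Sigma\preceq C_0\,\Id$ and $\sum_j(\Sigma_{jj}-1)^2=o(n)$. Assume that $\Gamma=\Sigma(\Id+\gamma\Sigma)^{-1}$ satisfies $\osc_r(\Gamma)\to0$ for every $r$. Observe $w\sim\cN(0,\Sigma)$ with parameters $(t,\gamma)$ and let $\hat w$ be the posterior mean. Then every subsequence has a further subsequence along which, for some $\lambda\in[1,\infty]$,\\
(a) $\frac1n\nabla\Lambda_{t,\gamma}(\Sigma)\to(J(\lambda),\frac12\cE_t(\lambda))$,\\
(b) for a uniform index $j$, conditionally on $j\notin T$, the pair $(\hat w_j,w_j)$ converges in law to $(a_\lambda,S)$.\\
Part (b) remains true for any $w'$ with $\EE|w-w'|^2=o(n)$, if the same function $\hat w$ is evaluated on the observations of $w'$.
\end{lemma}
\begin{proof}
Let $U$ be the complement of $T$ and $\bar w=\sqrt\gamma\,\Gamma x$. Under the posterior, $w=\bar w+\Gamma^{1/2}z$, where $z$ has law
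$$\pi(dz)\propto\exp\Big(-\frac{|z|^2}2-\sum_jV_j(w_j)\Big)dz.$$
Here $V_j$ is the negative log-likelihood of $y_j$ for $j\in T$, and $V_j=0$ for $j\in U$. By \eqref{eq:semigroup},
\begin{equation}\label{eq:BL}
\Cov_\pi(w)\preceq\Gamma\preceq C_0\,\Id .
\end{equation}
By \eqref{eq:W2stab}, the posterior laws of $w$ for two sets of data are at squared distance
\begin{equation}\label{eq:poststab}
\cW_2^2\le C\big(|x-\tilde x|^2+\#\{j:V_j\ne\tilde V_j\}\big).
\end{equation}
This shows that the last assertion of the lemma follows from (b).

\emph{Step 1: a Stein kernel.} We use a representation of Helffer--Sj\"ostrand type \cite{HS}. Fix the data and run the diffusion associated with $\pi$ from $z_0=z$. Let $\Delta_s$ be the diagonal matrix of the numbers $V_j''(w_j)$ at time $s$. The Jacobian $Q_s=\partial z_s/\partial z_0$ solves
$$\dot Q_s=-(\Id+\Gamma^{1/2}\Delta_s\Gamma^{1/2})Q_s,\qquad Q_0=\Id,$$
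so $\norm{Q_s}_{op}\le e^{-s}$. By \eqref{eq:semigroup}, for smooth Lipschitz $f$,
\begin{equation}\label{eq:stein}
\Cov_\pi(w_j,f(w_j))=\EE_\pi[k_j(z)f'(w_j)],\qquad k_j(z)=\int_0^\infty\EE\big(\Gamma^{1/2}Q_s\Gamma^{1/2}\big)_{jj}\,ds .
\end{equation}
Iterating the equation for $Q_s$ gives
$$\Gamma^{1/2}Q_s\Gamma^{1/2}=e^{-s}\sum_{r\ge0}(-1)^r\int_{s>s_1>\dots>s_r>0}\Gamma\Delta_{s_1}\Gamma\cdots\Delta_{s_r}\Gamma\ ds_1\cdots ds_r .$$
With an arbitrarily small error in operator norm, uniformly in $n$, we may restrict first to $s\le s_0$ and then to $r\le r_0$. The matrices $\Delta_s$ are bounded and vanish on $U$. So, by multilinearity, every diagonal $D_0$ with trace zero, entries in $\{0,\pm1\}$ and support in $U$ satisfies
$$|\Tr(D_0\Gamma\Delta_{s_1}\Gamma\cdots\Delta_{s_r}\Gamma)|\le C^rn\,\osc_r(\Gamma).$$
Consequently $\sum_j(D_0)_{jj}k_j(z)=o(n)$, uniformly in $D_0$, $z$ and the data. Give $D_0$ the value $1$ on the $\lfloor|U|/2\rfloor$ largest of the numbers $k_j(z)$, $j\in U$, and $-1$ on as many of the smallest. The sum is then their total deviation from a median, which is at least half of their total deviation from their average $\bar k(z)$. Hence
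\begin{equation}\label{eq:flat}
\sum_{j\in U}|k_j(z)-\bar k(z)|=o(n).
\end{equation}

\emph{Step 2: the kernel is nearly deterministic.} For two starting points and the same Brownian motion, $\norm{\Delta_s-\Delta_s'}_{HS}\le Ce^{-s}|z-z'|$. Duhamel's formula gives $\norm{Q_s-Q_s'}_{HS}\le Ce^{-s}|z-z'|$. Thus $\sum_{j\in U}k_j$ is $C\sqrt n$-Lipschitz, and its variance under $\pi$ is $O(n)$. By \eqref{eq:stein} with $f(u)=u$, its mean under $\pi$ is $\mathsf V=\sum_{j\in U}\Var_\pi(w_j)$.

To see that $\mathsf V$ concentrates, generate the data from a standard Gaussian vector as in the proof of Lemma \ref{lem:copy}. Apply Lemma \ref{lem:decouple} to $\omega=\one\{\mathsf V>\EE\mathsf V\}$. For the two resulting sets of data, the right side of \eqref{eq:poststab} has expectation $o(n)$. Together with \eqref{eq:BL} this gives $\EE|\mathsf V-\mathsf V'|=o(n)$, so $\EE|\mathsf V-\EE\mathsf V|=o(n)$ by \eqref{eq:conc}.

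Now $|U|/n\to1-t$ and $\EE\mathsf V\le(1-t)\Tr\,\Sigma$. By \eqref{eq:flat}, along a subsequence there is a constant $v=1/\lambda\in[0,1]$ with
$$\EE\sum_{j\in U}\EE_\pi|k_j-v|=o(n).$$

\emph{Step 3: the central limit theorem.} Let $\chi_j(\theta)=\EE_\pi e^{\mathrm i\theta(w_j-\hat w_j)}$. By \eqref{eq:stein}, $|\chi_j'(\theta)+v\theta\chi_j(\theta)|\le|\theta|\,\EE_\pi|k_j-v|$, and hence
$$|\chi_j(\theta)-e^{-v\theta^2/2}|\le\tfrac12\theta^2\,\EE_\pi|k_j-v| .$$
Take $j$ uniform and condition on $j\in U$. The posterior law of $w_j-\hat w_j$ converges weakly to $\cN(0,v)$ in probability. Since $w_j$ converges in law to $\cN(0,1)$, the identity $\EE e^{\mathrm i\theta w_j}=\EE[e^{\mathrm i\theta\hat w_j}\chi_j(\theta)]$ shows that $\hat w_j$ converges in law to $\cN(0,1-v)$. So the posterior law of $w_j$, as a random measure, converges in distribution to $\cN(a_\lambda,1/\lambda)$. This proves (b).

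Conditioning on $j\in U$ is the same as withholding $y_j$. By \eqref{eq:derivs}, both coordinates of $\frac1n\nabla\Lambda$ are therefore expectations of functionals of this random measure. The first is the entropy of the label. The second is half the expected variance after the label is revealed with probability $t$. Both functionals are continuous in $\cW_2$ and are bounded by one plus the second moment. Since $\EE w_j^4\le3C_0^2$, part (a) follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:HJ}}
Let $\mathcal S$ be the class of $C^1$ solutions $\phi$ of \eqref{eq:HJ} on $(0,1)\times(0,\infty)$ for which $\partial_\gamma\phi$ is $C_0^2$-Lipschitz in $\gamma$. If functions with this Lipschitz bound converge locally uniformly, then so do their $\gamma$-derivatives. Integrating \eqref{eq:HJ} in $t$, we see that $\mathcal S$ is closed under locally uniform limits.

Fix a regular $\eps$. By Theorem \ref{thm:vertex} and a diagonal argument, there are events $\Omega_n$, determined by $\cO$ and of probability $1-o(1)$, on which $\sum_j(\Sigma_{jj}-1)^2=o(n)$ and the three estimates of that theorem hold without the outer expectation. We may arrange this for all $r$ and all rational $(t',\gamma')$, and so by equicontinuity for all $(t',\gamma')$. Pass to a subsequence along which $\frac1n\EE\Lambda_{t',\gamma'}(\Sigma)$ converges locally uniformly to a function $\phi^\eps(t',\gamma')$.

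For any sequence of outcomes in $\Omega_n$, the functions $\frac1n\Lambda_{t',\gamma'}(\Sigma)$ converge to $\phi^\eps$. Their second derivatives in $\gamma'$ are bounded by $C_0^2$, by \eqref{eq:IMMSE} and \eqref{eq:BL}. By Lemma \ref{lem:generic}(a) they satisfy \eqref{eq:HJ} in the limit, at every point. The argument of the first paragraph gives $\phi^\eps\in\mathcal S$.

The value $\lambda^\eps$ which Lemma \ref{lem:generic} provides at $(t,\gamma)$ is determined by $\partial_\gamma\phi^\eps(t,\gamma)$. So it depends neither on the outcomes nor on further subsequences. Apply the last assertion of that lemma to $w'\sim\cL(w\mid\cO)$, the true row of vertex $n+1$. By exchangeability, we obtain an estimator $\hat a$ which does not use $Y_{12}$, and for which $(\hat a,S_{12})$ converges in law to $(a_{\lambda^\eps},S)$.

It remains to relate $\phi^\eps$ to $F$. Let $F_n^+$ be defined as $F_n$, for the model on $n+1$ vertices. The last row adds $O(n)$ to the total information, so $F_n^+-F_n\to0$ locally uniformly. Let $\mathcal R$ denote the auxiliary observations in that row, and put $\psi_n(t',\gamma')=\frac1n\Lambda_{t',\gamma'}(w\mid\cO,\mathcal R)$. By \eqref{eq:derivs} and exchangeability,
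\begin{equation}\label{eq:exch}
\nabla\psi_n(t,\gamma)=\nabla_{t,\gamma}F_n^+(t,\gamma,\eps).
\end{equation}
The observations $\mathcal R$ carry information at most $\eps L^2n/2$, so removing them changes $\psi_n$ by at most $\eps L^2/2$. Theorem \ref{thm:vertex}(a) and Lemma \ref{lem:cont} then give $\limsup_n|\psi_n-\phi^\eps|\le\eps L^2/2$, locally uniformly.

Let $\eps\to0$ through regular values along which $\phi^\eps$ converges to some $\phi\in\mathcal S$. Then $\lambda^\eps\to\lambda$, where $\nabla\phi(t,\gamma)=(J(\lambda),\frac12\cE_t(\lambda))$. Along a diagonal subsequence we have $\eps_n\to0$, $\psi_n\to\phi$ and $F_n^+(\cdot,\cdot,\eps_n)\to F$, and $(\hat a,S_{12})$ converges in law to $(a_\lambda,S)$. All these functions are separately concave, so \eqref{eq:concave} and \eqref{eq:exch} give $\nabla F(t,\gamma)=\nabla\phi(t,\gamma)$.\qed

\section{Proof of Theorem \ref{thm:main}(a)}
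\subsection{The initial condition}
Write $\cU(\mu)=\iint\ln|x-y|\,d\mu(x)d\mu(y)$. We recall three facts from free probability.
\begin{itemize}
\item The measure $\mu_\tau$ exists for every $\rho$, has mean $0$ and variance $1+\tau$, and is weakly continuous in $\rho$. It is the free convolution of $\mu_0$ with the semicircle law of variance $\tau$ \cite{Maa,BV}.
\item Its Cauchy transform satisfies $g_\tau(z)=g_0(z-\tau g_\tau(z))$, and for $\tau>0$ it has a density $f_\tau\le1/(\pi\sqrt\tau)$ \cite{Bia}.
\item If $\rho$ has compact support, then so does $\mu_\tau$, and $\frac d{d\tau}\cU(\mu_\tau)=\frac{2\pi^2}3\int f_\tau^3$ \cite{Voi}.
\end{itemize}
The next lemma is a version of the known formula for denoising an invariant matrix \cite{MKMZ,PBM}. We include a short proof.

\begin{lemma}\label{lem:initial}
Under \eqref{eq:hyp} and \eqref{eq:bounded}, $F_n(0,\gamma,0)\to\cI_\rho(\gamma)$.
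\end{lemma}
\begin{proof}
Let $\tau=1/\gamma$ and let $W$ be a GOE matrix with off-diagonal variance one. Put $R=(S-\norm{\alpha}_1\Id+\sqrt\tau\,W)/\sqrt n$. The diagonal carries information $O(n)$, so
$$NF_n(0,\gamma,0)=\Ent[R]-\Ent\big[\sqrt{\tau/n}\,W\big]+O(n).$$
In the Wick expansion of the moments of $(S-\norm\alpha_1\Id)/\sqrt n$, the centering removes the cycles of column indices of length one. A cycle of length $l\ge2$ has weight $\sum_k(\sqrt n\alpha_k)^l=n\int x^{l-2}d\rho_n$. The usual genus expansion (see \cite{MS}) therefore shows that the moments of the spectral measure of $R$ converge in $L^2$ to those of $\mu_\tau$.

An orthogonally invariant random matrix with a density and ordered eigenvalues $\theta$ has entropy
\begin{equation}\label{eq:weyl}
\Ent[\theta]+\EE\sum_{i<j}\ln|\theta_i-\theta_j|+c_n,
\end{equation}
where $c_n$ depends only on $n$. For $R$ we have $\Ent[\theta]\le Cn$. Truncating the logarithm from below gives $\Ent[R]\le c_n+N\cU(\mu_\tau)+o(n^2)$.

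For the reverse inequality, let $R'$ have the same eigenvectors as $R$. Take its eigenvalues independent and uniform on intervals of length $\sqrt\tau/n$, centered at the $(i-\frac12)/n$ quantiles of $\mu_\tau$. The density bound gives $|\theta_i'-\theta_j'|\ge\sqrt\tau\,|i-j|/n$, so \eqref{eq:weyl} yields $\Ent[R']=c_n+N\cU(\mu_\tau)+o(n^2)$. Also $\EE\norm{R-R'}_{HS}^2=o(n)$. After scaling the noise to unit variance, \eqref{eq:PW} gives $\Ent[R']\le\Ent[R]+o(n^2)$.

The same argument applies to $\sqrt{\tau/n}\,W$. The semicircle law of variance $\tau$ has $\cU=\frac12\ln\tau-\frac14$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:free}
For every $\rho$, the function $\cI_\rho$ is Lipschitz on $[0,\infty)$ and $C^1$ on $(0,\infty)$. The function $e_\rho=2\cI_\rho'$ is positive, $\gamma e_\rho(\gamma)$ is nondecreasing, and $1/e_\rho(\gamma)-\gamma$ is nondecreasing and at least $1$. Both $\cI_\rho(\gamma)$ and $e_\rho(\gamma)$ are weakly continuous in $\rho$.
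\end{lemma}
\begin{proof}
The bounds on the variance and density of $\mu_\tau$ show that $\cI_\rho(\gamma)$ is weakly continuous in $\rho$. Every compactly supported $\rho$ arises in Lemma \ref{lem:initial}. So every $\cI_\rho$ is a pointwise limit of functions $F_n(0,\cdot,0)$, and is concave, nondecreasing and $\frac12$-Lipschitz.

The main point is that $\cI_\rho$ is convex in $\ln\gamma$. We may assume that $\rho$ has compact support, and we have to show that $\tau\int f_\tau^3$ is nondecreasing in $\tau$. Let $\mathrm{Im}\,z>0$ and $z_0=z-\tau g_\tau(z)$, so that $z=z_0+\tau g_0(z_0)$. Taking imaginary parts gives $\tau\int|z_0-x|^{-2}d\mu_0(x)<1$. Thus $b=\tau g_0'(z_0)$ has $|b|<1$, and
$$\mathrm{Re}\,\tau g_\tau'(z)=\mathrm{Re}\,\frac b{1+b}<\frac12 .$$
The same relation gives $\partial_\tau g_\tau+g_\tau g_\tau'=0$. Fix $\eta>0$ and write $g_\tau(x+\mathrm i\eta)=u-\mathrm i\pi f$. Then $\partial_\tau f+\partial_x(uf)=0$ and $\partial_xu<1/(2\tau)$. Integrating by parts,
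$$\frac d{d\tau}\int f^3\,dx=-2\int f^3\,\partial_xu\,dx\ge-\frac1\tau\int f^3\,dx .$$
So $\tau\int f^3$ is nondecreasing. As $\eta\to0$, the Poisson integral $f$ converges to $f_\tau$ in $L^3$, which proves the convexity.

A function which is concave in $\gamma$ and convex in $\ln\gamma$ is $C^1$ on $(0,\infty)$. So $e_\rho$ is continuous, $\gamma e_\rho$ is nondecreasing, and by \eqref{eq:concave} $e_\rho$ is continuous in $\rho$. If $e_\rho$ vanished at one point, these monotonicity properties would force $\cI_\rho\equiv0$. But $\cI_\rho(1/\tau)-\frac14$ is the mean of $\ln(|x-y|/\sqrt\tau)$ under $\mu_\tau\otimes\mu_\tau$. The mean of its negative part is bounded, by the density bound. The mean of its positive part diverges as $\tau\to0$, because $\mu_0$ is not a point mass. Hence $e_\rho>0$.

Finally, $e_n=2\partial_\gamma F_n(0,\gamma,0)$ satisfies $e_n(0)=1$ and $e_n'\le-e_n^2$, by \eqref{eq:IMMSE} and the Cauchy--Schwarz inequality. So $1/e_n-\gamma$ is nondecreasing and at least $1$. This passes to the limit by \eqref{eq:concave}.
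\end{proof}

\subsection{A classical solution}
\begin{lemma}\label{lem:classical}
Let $\rho$ be arbitrary and $\sigma\ge0$. For $(t,\gamma)\in[0,1]\times[0,\infty)$ other than $(0,0)$, there is a unique pair $\beta>0$, $\lambda\in[1,\infty)$ with
\begin{equation}\label{eq:system}
e_\rho(\beta)=\cE_t(\lambda)=\frac1{\beta+\lambda-\gamma}.
\end{equation}
It is continuous in $(t,\gamma,\sigma,\rho)$, and locally Lipschitz in $(t,\gamma)$ where $\gamma>0$. In that region the function
$$\Psi(t,\gamma)=\cI_\rho(\beta)+tJ(\lambda)+\frac12\ln\frac\lambda{\beta+\lambda-\gamma}$$
is $C^1$, with $\nabla\Psi=(J(\lambda),\frac12\cE_t(\lambda))$ and $\Psi(0,\gamma)=\cI_\rho(\gamma)$.
\end{lemma}
\begin{proof}
For $e\in(0,1]$ let $\beta(e)=\inf\{\beta>0:e_\rho(\beta)\le e\}$. By Lemma \ref{lem:free}, $\beta(e)$ is a $1$-Lipschitz function of $1/e$, we have $\beta(e)\le1/e-1$, and $e\beta(e)$ is nonincreasing. Put
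$$\Theta(\lambda)=e\beta(e)+\lambda e-\gamma e,\qquad\text{where }e=\cE_t(\lambda).$$
A solution of \eqref{eq:system} satisfies $\Theta=1$. Conversely, $\Theta=1$ gives $\beta(e)=\gamma+1/e-\lambda$. This is positive by Lemma \ref{lem:scalar}, so $e_\rho(\beta(e))=e$ and \eqref{eq:system} holds.

Each of the terms $e\beta(e)$, $\lambda e$ and $-\gamma e$ is nondecreasing in $\lambda$. The second increases strictly if $t>0$, and the third has derivative at least $\gamma e^2$. Moreover $\Theta(1)\le1$, while $\Theta(\lambda)\to1+\sup_\beta\beta e_\rho(\beta)>1$ as $\lambda\to\infty$. This gives existence and uniqueness. Strict monotonicity gives continuity in the parameters, and the lower bound on the derivative gives the Lipschitz property.

By Lemma \ref{lem:scalar}, $tJ'+1/(2\lambda)=e/2$. So, almost everywhere,
$$d\Psi=\frac e2\,d\beta+J\,dt+\frac e2\,d\lambda-\frac e2\,(d\beta+d\lambda-d\gamma)=J\,dt+\frac e2\,d\gamma .$$
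The right side is continuous, so $\Psi$ is $C^1$. At $t=0$ we have $e=1/\lambda$ and $\beta=\gamma$.
\end{proof}

\subsection{Identification of the limit}
A Lipschitz function which satisfies \eqref{eq:HJ} almost everywhere need not be determined by its initial values. Here concavity in $\gamma$ restores uniqueness, without any convexity assumption on $\cH$.

\begin{lemma}\label{lem:unique}
Under \eqref{eq:hyp} and \eqref{eq:bounded}, $F_n(t,\gamma,0)\to\Psi(t,\gamma)$.
\end{lemma}
\begin{proof}
Let $F$ be a subsequential limit and $u=F-\Psi$. By Theorem \ref{thm:HJ} and Rademacher's theorem, $F$ satisfies \eqref{eq:HJ} almost everywhere, and $\Psi$ satisfies it everywhere in $\{\gamma>0\}$. By Lemma \ref{lem:initial}, $u(0,\cdot)=0$. Both $t$-derivatives lie in $[0,\ln2]$, so $u$ is bounded.

\emph{Step 1: $u\ge0$.} Fix $\delta>0$ and $t_1<1$, and let $B$ be as in Lemma \ref{lem:scalar}. The function
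$$u(t,\gamma)+\delta\big(\gamma+1/\gamma+(2B+1)t\big)$$
attains its minimum over $[0,t_1]\times(0,\infty)$ at some $(t_0,\gamma_0)$. Suppose that $t_0>0$. The concave function $F(t_0,\cdot)$ is touched from below at $\gamma_0$ by a $C^1$ function, so it is differentiable there. By \eqref{eq:concave}, $\partial_\gamma F$ has a limit at $(t_0,\gamma_0)$ along points of differentiability, and by \eqref{eq:HJ} so does $\partial_tF$. Hence the Lipschitz function $F$ is differentiable at $(t_0,\gamma_0)$ and satisfies \eqref{eq:HJ} there.

Minimality gives $\partial_\gamma u\ge-\delta$ and $\partial_tu\le-(2B+1)\delta$ at this point. Since $0\le\partial_e\cH\le B$, the first inequality implies
$$\partial_tu=\cH(t_0,2\partial_\gamma F)-\cH(t_0,2\partial_\gamma\Psi)\ge-2B\delta,$$
a contradiction. So $t_0=0$ and the minimum is nonnegative. Now let $\delta\to0$ and $t_1\to1$.

\emph{Step 2: $u\le0$.} We work on a compact subset of $[0,1]\times(0,\infty)$. As $F$ is concave in $\gamma$ and $\partial_\gamma\Psi$ is locally Lipschitz, at every point of differentiability and for all small $s$,
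$$0\le u(t,\gamma+s)\le u(t,\gamma)+s\,\partial_\gamma u(t,\gamma)+Cs^2 .$$
Since $|\partial_\gamma u|\le1$, we may take $s$ to be a small constant multiple of $-\partial_\gamma u$. This gives $(\partial_\gamma u)^2\le Cu$. Put $b=2\partial_e\cH(t,2\partial_\gamma\Psi)$, a locally Lipschitz function with values in $[0,2B]$. A Taylor expansion of $\cH$ yields
$$\partial_tu-b\,\partial_\gamma u\le C(\partial_\gamma u)^2\le Cu\qquad\text{almost everywhere.}$$
The flow of $\dot\gamma=-b(t,\gamma)$ is locally bi-Lipschitz. Every point with $\gamma>0$ is reached from $t=0$ by a trajectory which stays in a compact set, because $\gamma$ increases at bounded speed when time is reversed. Along almost every trajectory $\frac d{dt}u\le Cu$, and Gr\"onwall's inequality gives $u=0$. By continuity, $u$ vanishes everywhere.
\end{proof}

\subsection{Removing the smoothing}\label{sec:remove}
Assume now only \eqref{eq:hyp}. Then $\norm\alpha_\infty\to0$, so $S_{12}$ converges in law to $\cN(0,1)$ and $t_{p,\alpha}\to t_p$. Let $A=(A_{ij})_{i<j}$ be the edge indicators of $G(n,p,\alpha)$. From here on, $J$, $\cE$ and $\Psi$ refer to $\rho$ and $\sigma=0$.

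For large $L$ with $\rho(\{L\})=0$, let $\alpha^L$ be obtained from $\alpha$ by setting the coordinates above $L/\sqrt n$ to zero and renormalizing. It satisfies \eqref{eq:hyp} and \eqref{eq:bounded}, with $2L$ in place of $L$, and its limit measure tends to $\rho$ as $L\to\infty$. Build its inner products $S^L$ from the same $Z$, and let $Y$ be their smoothed labels. Both
\begin{equation}\label{eq:close}
\EE(S_{12}-S_{12}^L)^2=\norm{\alpha-\alpha^L}_2^2\qquad\text{and}\qquad\PP(A_{12}\ne Y_{12})
\end{equation}
tend to $0$ when $n\to\infty$ and then $L\to\infty$, $\sigma\to0$. Lemmas \ref{lem:cont}, \ref{lem:classical} and \ref{lem:unique} give
\begin{equation}\label{eq:hard}
\frac1N\Lambda_{t,\gamma}\big((S_{ij})_{i<j},A\big)\longrightarrow\Psi(t,\gamma),\qquad0<t\le1,\quad\gamma\ge0 .
\end{equation}
At $(t,\gamma)=(1,0)$ the left side is $\Ent[G]/N$, and \eqref{eq:system} becomes \eqref{eq:fixed}. Denote the expression in braces in Theorem \ref{thm:main} by $\mathcal P(\gamma,\lambda)$. Then $\Psi(1,0)=\mathcal P(\gamma_*,\lambda_*)$.

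It remains to recognize this value. The derivative $\partial_\gamma\mathcal P(\gamma,\lambda_*)$ has the sign of $\lambda_*-(1/e_\rho(\gamma)-\gamma)$, which is nonincreasing and vanishes at $\gamma_*$. So $\sup_\gamma\mathcal P(\gamma,\lambda_*)=\mathcal P(\gamma_*,\lambda_*)$. Along the ray $(\gamma,\lambda)=(s\gamma_*,s\lambda_*)$,
$$2s\,\frac{d\mathcal P}{ds}=\gamma e_\rho(\gamma)+\lambda\cE(\lambda)-1 .$$
By Lemmas \ref{lem:scalar} and \ref{lem:free} this is strictly increasing in $s$, and it vanishes at $s=1$. Hence $\sup_\gamma\mathcal P(\gamma,\lambda)>\mathcal P(\gamma_*,\lambda_*)$ for every $\lambda\ne\lambda_*$. This proves Theorem \ref{thm:main}(a).\qed

\section{Proof of Theorem \ref{thm:main}(b)}
\subsection{Lower bound}
By \eqref{eq:derivs} and concavity, $\EE\Var(S_{12}\mid G)\ge\frac2{\gamma N}(\Lambda_{1,\gamma}-\Lambda_{1,0})$ for every $\gamma>0$. By \eqref{eq:hard}, the right side tends to $\frac2\gamma(\Psi(1,\gamma)-\Psi(1,0))$. By Lemma \ref{lem:classical}, this tends to $\cE(\lambda_*)$ as $\gamma\to0$.

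\subsection{Upper bound}
Concavity says nothing in this direction at $\gamma=0$, since a very weak Gaussian observation might in principle be of real help. We rule this out by showing that the estimator of Theorem \ref{thm:HJ} can be recovered from the conditional probability of an edge given the other edges.

Hypothesis \eqref{eq:hyp} is unaffected by a shift of the index, so we may work with $n+1$ vertices and let $N$ denote the number of their pairs. It suffices to prove the bound along a subsequence of any given subsequence. Fix $t\in(0,1)$ and let $\lambda$ solve \eqref{eq:system} at $(t,0)$. By continuity in Lemma \ref{lem:classical}, $\Psi(\cdot,0)$ has derivative $J(\lambda)$ at $t$.

Apply Theorem \ref{thm:HJ} to $\alpha^L$ with $\sigma,\gamma>0$. By Lemma \ref{lem:unique} the limit is differentiable, and the parameter given by the theorem is the solution of the corresponding system \eqref{eq:system}. A diagonal argument produces a subsequence along which $L\to\infty$, the numbers $\sigma$, $\gamma$, $\eps L^2$ and those in \eqref{eq:close} tend to $0$, and
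$$(\hat a,S_{12},A_{12})\longrightarrow(a_\lambda,S,Y)\quad\text{in law,}\qquad\text{where }Y=\one\{S\ge t_p\}.$$

Let $\cA$ consist of $T\setminus\{12\}$ and the values $A_{ij}$ on this set. Let $\cB$ consist of $\cA$, the smoothed labels $Y_{ij}$ on the same set, and all the continuous observations $\cG$. Then $\hat a$ is a function of $\cB$. The observations $\cG$ carry information $o(n^2)$, and the smoothed labels have entropy $o(n^2)$ given $A$. So, by \eqref{eq:hard}, both
$$\frac1N\Ent[A_T\mid T]\qquad\text{and}\qquad\frac1N\Ent[A_T,Y_T\mid T,\cG]$$
converge to $\Psi(\cdot,0)$, as functions of the probability of revealing a pair. Both are concave, and their derivatives at $t$ are $\Ent[A_{12}\mid\cA]$ and $\Ent[A_{12},Y_{12}\mid\cB]$. By \eqref{eq:concave}, and since $\PP(A_{12}\ne Y_{12})\to0$,
$$\Ent[A_{12}\mid\cA]\to J(\lambda)\qquad\text{and}\qquad\Ent[A_{12}\mid\cB]\to J(\lambda).$$
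By Pinsker's inequality, $q_{\cA}=\PP(A_{12}=1\mid\cA)$ and $q_{\cB}=\PP(A_{12}=1\mid\cB)$ satisfy $\EE(q_{\cA}-q_{\cB})^2\to0$.

Pass to a subsequence along which $(q_{\cB},\hat a,S_{12},A_{12})$ converges in law to $(q,a_\lambda,S,Y)$. For bounded continuous $f$ we have $\EE[(A_{12}-q_{\cB})f(q_{\cB},\hat a)]=0$, so in the limit $q=\PP(Y=1\mid q,a_\lambda)$. Also $\EE h(q)=J(\lambda)=\Ent[Y\mid a_\lambda]$. Since $h$ is strictly concave, this forces
$$q=\PP(Y=1\mid a_\lambda)=\Phi\big(\sqrt\lambda\,(a_\lambda-t_p)\big).$$
Thus $q$ determines $a_\lambda$. For every $\delta>0$ there is therefore a bounded continuous $f$ with $\EE(S-f(q,Y))^2\le\cE(\lambda)+\delta$. The estimator $f(q_{\cA},A_{12})$ uses only the graph and the independent set $T$, and $S_{12}^2$ is uniformly integrable. Hence
$$\limsup\EE\Var(S_{12}\mid G)\le\cE(\lambda)+\delta .$$
Let $\delta\to0$ and $t\to1$, so that $\lambda\to\lambda_*$. This proves Theorem \ref{thm:main}(b).

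In Section \ref{sec:remove} and in this section, we used only that $(S,A)$ is an exchangeable function of the rows of $Z$, that $S_{12}$ has a bounded fourth moment, and that $\EE(S_{12}-S_{12}^L)^2$ and $\PP(A_{12}\ne Y_{12})$ are small. All of this holds for the spherical graph, coupled to the isotropic Gaussian one by $S_{ij}=\sqrt d\,\langle Z_i,Z_j\rangle/(|Z_i||Z_j|)$. This gives the last assertion of the theorem.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Continuity and the finiteness of $\lambda_*$ are part of Lemma \ref{lem:classical}. By Lemma \ref{lem:free}, $\cI_\rho(\gamma)\le\frac12\ln(1+\gamma)$, so $\sup_\gamma\mathcal P(\gamma,1)=J(1)=h(p)$. The minimizer $\lambda_*$ is unique and $\cE$ is strictly decreasing. It therefore suffices to show that $\lambda_*=1$ exactly when $\rho=\delta_0$.

If $\rho=\delta_0$, then $\cI_\rho(\gamma)=\frac12\ln(1+\gamma)$ and \eqref{eq:fixed} gives $\lambda_*=1$. Conversely, if $\lambda_*=1$, then $1/e_\rho(\gamma)-\gamma=1$ on $(0,\gamma_*]$, so $\cI_\rho(\gamma_*)=\frac12\ln(1+\gamma_*)$. Then $\mu_{1/\gamma_*}$ has the same value of $\cU$ as the semicircle law of equal variance. That law is the unique maximizer of $\cU$ among centered laws of this variance \cite{Voi}. So $\mu_{1/\gamma_*}$ is semicircular, and $\rho=\delta_0$.
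\end{proof}

\end{document}
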